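# Square-root cancellation in the Cohen–Lenstra average over function fields via the homology of dihedral Hurwitz spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $\epsilon>0$ and a sufficiently large prime $\ell$. For large fixed $q$, we count the $\ell$-torsion in the class groups of quadratic extensions of $\mathbb F_q(t)$ of discriminant $X$ with an error of at most $X^{1/2+\epsilon}$. We deduce this from a topological theorem: the Hurwitz space of dihedral covers of order $2\ell$ with $n$ branch points has no unstable rational homology in degrees up to $(1-\epsilon)n$.

## 1. Introduction

For an odd prime $\ell$, Cohen and Lenstra [CL] conjectured that the class group of a quadratic field has on average $1$ surjection to $\mathbb Z/\ell$ in the imaginary case, and $1/\ell$ in the real case. Over $\mathbb F_q(t)$, these averages count points on Hurwitz spaces. Ellenberg, Venkatesh and Westerland [EVW] proved that the homology of these spaces stabilizes. Landesman and Levy [LL] identified the stable homology, and so proved the conjectured averages for $q$ large relative to $\ell$.

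The error term is governed by the unstable homology, which is much less understood. Hough [Ho] predicted that the total count up to discriminant $X$ has a secondary term of order $X^{1/2+1/\ell}$. For $\ell=3$ this is the $X^{5/6}$ term in the count of cubic fields; see [Ah, Ku] for function fields. For large $\ell$ it amounts to nearly square-root cancellation. The best previous bounds we know of are due to Ma [Ma], who obtained the exponent $9/10+\epsilon$ for every $\ell$, and better exponents for some small $\ell$ by machine computation.

In this paper we show that the exponent tends to $1/2$ as $\ell$ grows.

### 1.1. Results on the Cohen–Lenstra average

Let $\mathcal{MH}_{n,q}$ be the set of fields $K=\mathbb F_q(t)(\sqrt f)$ with $f$ monic and squarefree of degree $n$. Let $\mathcal O_K$ be the integral closure of $\mathbb F_q[t]$ in $K$. Put $\kappa_n=1$ for $n$ odd and $\kappa_n=1/\ell$ for $n$ even.

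**Theorem 1.1.1.** *For every $\epsilon>0$ there is an $\ell_0$ with the following property. Let $\ell\ge\ell_0$ be prime, and let $q\ge(2\ell)^{2/\epsilon}$ be a prime power coprime to $2\ell$. Then for all $n\geq n_0(\ell,\epsilon)$,*
$$\Bigl|\sum_{K\in\mathcal{MH}_{n,q}}\bigl|\operatorname{Surj}(\operatorname{Cl}(\mathcal O_K),\mathbb Z/\ell)\bigr|-\kappa_n\,(q^n-q^{n-1})\Bigr|\le q^{(1/2+\epsilon)n}.$$

### 1.2. Homology of dihedral Hurwitz spaces

Let $\operatorname{Hur}_n$ be the pointed Hurwitz space of covers of the disc with $n$ branch points, with group the dihedral group of order $2\ell$, and with reflections as local monodromy. It is a finite cover of the configuration space $\operatorname{Conf}_n$ of $n$ unordered points in $\mathbb C$.

**Theorem 1.2.1.** *For every $\epsilon>0$ there is an $\ell_0$ with the following property. If $\ell\ge\ell_0$ is prime, $n\ge n_0(\ell,\epsilon)$, and $Z$ is a component of $\operatorname{Hur}_n$, then*
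$$H_i(Z;\mathbb Q)\longrightarrow H_i(\operatorname{Conf}_n;\mathbb Q)$$
*is an isomorphism for all $i\le(1-\epsilon)n$.*

Since $H_i(\operatorname{Hur}_n)=0$ for $i\ge n$, this determines the rational homology in all but a proportion $\epsilon$ of the degrees. The slope proved for general $\ell$ in [Ma] is $1/5$.

**Remark 1.2.2.** Hough's prediction suggests that the exact slope is $1-2/\ell$, so that $\ell$ must be large in both theorems. We do not prove this exact value, and we do not make $\ell_0$ explicit. We treat only the group $\mathbb Z/\ell$, and we do not obtain the full Cohen–Lenstra distribution for a fixed $q$.

### 1.3. Idea of the proof

By [ETW], the homology of $\operatorname{Hur}_n$ is the Ext of a quantum shuffle algebra. We reduce this algebra modulo $\ell$ and degenerate the functions on $\mathbb F_\ell$ to $\mathbb F_\ell[x]/(x^\ell)$. Heckenberger, Meir and Vendramin [HMV] used such a degeneration to study Nichols algebras. The result has a second grading, and breaks into Hopf algebras $S_\mu$ indexed by rational slopes $0\le\mu\le\ell-1$. The two extreme slopes account for the stable homology. We must show that the other slopes have very little Ext.

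The main tool is Theorem 3.3.1: in characteristic zero, a cofree Hopf algebra with no square-zero elements has Ext vanishing lines of every slope. Its proof uses the formality of $\mathbb E_2$ and twisted Hochschild homology.

To apply it, we compare each $S_\mu$ with a Hopf algebra in characteristic zero. For bounded $\mu$ we can simply forget the relation $x^\ell=0$. For $\mu$ far from both ends, we degenerate to a model depending polynomially on one parameter $\lambda$. We show that for each complex $\lambda\notin\mathbb Z$ a suitable model is a domain, using an auxiliary $p$-adic absolute value for which $\lambda\notin\mathbb Z_p$. Spreading out then treats all slopes at once for large $\ell$.

### 1.4. Outline

Section 2 sets up the shuffle algebras. Section 3 contains the general algebra. We prove Theorem 1.2.1 in Section 4, and deduce Theorem 1.1.1 in Section 5.

## 2. Notation for Hurwitz spaces and shuffle algebras

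### 2.1. Hurwitz spaces

Identify the reflections with $\mathbb F_\ell$. Then $\operatorname{Hur}_n$ is the homotopy quotient of $\mathbb F_\ell^n$ by the braid group $B_n$, whose generators act by $(x,y)\mapsto(y,2y-x)$.

**Theorem 2.1.1** ([LL, §1.4]). *Fix $i$. For $n$ large, every component of $\operatorname{Hur}_n$ maps isomorphically to $\operatorname{Conf}_n$ on $H_i(-;\mathbb Q)$. In particular, if $i\ge2$, then $H_i(\operatorname{Hur}_n;\mathbb Q)=0$ for $n$ large.*

Let $V$ be a ring of functions on $\mathbb F_\ell$, or $\mathbb C[x]$, or $\mathbb F_\ell[x]/(x^\ell)$. In each case $V\otimes V$ has the braiding
$$(\sigma P)(x,y)=P(2x-y,x).$$
The *shuffle algebra* $\mathfrak A(V)$ is $\bigoplus_n V^{\otimes n}$, where $u*w$ is the sum over all shuffles of their positive braid lifts applied to $u\otimes w$, with each generator acting by $-\sigma$. It is a braided bialgebra under deconcatenation. We call $n$ the *weight*. For a connected weight-graded algebra $A$ over a field $k$, we write $\operatorname{Ext}^{j,n}_A$ for the weight $n$ part of $\operatorname{Ext}^j_A(k,k)$.

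**Theorem 2.1.2** ([ETW, Theorem 1.3]). *If $V$ is the space of $\mathbb Q$-valued functions on $\mathbb F_\ell$, then $H_i(\operatorname{Hur}_n;\mathbb Q)\cong\operatorname{Ext}^{n-i,n}_{\mathfrak A(V)}$.*

### 2.2. Words and slopes

Let $V$ be $\mathbb C[x]$ or $\mathbb F_\ell[x]/(x^\ell)$, and put $v_e=x^e$. Then $\mathfrak A(V)$ has a basis of words $v_{e_1}\cdots v_{e_n}$, and
$$\sigma(v_i\otimes v_j)=\sum_k\binom ik2^k(-1)^{i-k}\,v_{j+k}\otimes v_{i-k}.\tag{2.1}$$
So the product $u*w$ of two words is a sum of *terms*, described as follows. A term is a shuffle, together with a *transfer* $k_{xy}\ge0$ for each letter $x$ of $u$ and each letter $y$ of $w$ placed before it. The exponent $e_x$ drops by $k_x=\sum_yk_{xy}$, and the exponent $e_y$ rises by $\sum_xk_{xy}$. The coefficient is
$$\pm\prod_x\frac{2^{k_x}\,e_x(e_x-1)\cdots(e_x-k_x+1)}{\prod_yk_{xy}!}.\tag{2.2}$$
The sign depends on the exponents only through their parities.

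Fix $\mu\in\mathbb Q$. The *heights* of a word are $h_r=e_1+\dots+e_r-r\mu$. The word is *Dyck of slope $\mu$* if all $h_r\ge0$ and $h_n=0$. It is a *block* if moreover $h_r>0$ for $0<r<n$. Every Dyck word is uniquely a concatenation of blocks.

In a term of $u*w$, the height after a given letter is
$$h=h'+h''+\tau.\tag{2.3}$$
Here $h'$ is the height after that letter in its own word, $h''$ is the height reached so far in the other word, and $\tau$ is the sum of the transfers across this position.

Hence the Dyck words of slope $\mu$ span a subalgebra. We call it $S^{\mathbb C}_\mu$ or $S^\ell_\mu$, according to $V$. Cutting words at height zero makes it a Hopf algebra, which is cofree as a coalgebra on the blocks. No transfer crosses such a cut, so the braiding reduces to a sign. If $\mu=b/a$ in lowest terms, this sign is $(-1)^{kk'a(a+b)}$ on weights $ka$ and $k'a$. After rescaling the weights, we therefore have a connected graded Hopf algebra in the sense of Milnor and Moore [MM].

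## 3. Algebra setup

In §§3.1 and 3.2, algebras are connected and finite dimensional in each weight. Filtrations are finite in each weight.

### 3.1. Rates

**Definition 3.1.1.** Let $t_j(A)$ be the least $n$ with $\operatorname{Ext}^{j,n}_A\ne0$, or $\infty$ if there is none. The *rate* of $A$ is $\alpha(A)=\inf_{j\ge1}j/t_j(A)$.

The first part of the next lemma says that a finite amount of vanishing gives a vanishing line. Compare [Ma].

**Lemma 3.1.2.**

1. *We have $\alpha(A)\le\eta$ if and only if, for every $\eta'>\eta$, there is a $C$ such that $\operatorname{Ext}_A^{j,n}=0$ for $j>\eta'n+C$.*
2. *If $A$ is a free module over a subalgebra $A'$, then $\alpha(A')\le\alpha(A)$.*
3. *For any multiplicative filtration, $\alpha(A)\le\alpha(\operatorname{gr}A)$.*
4. *In a flat family of algebras, the condition $\alpha<\eta$ is open.*

*Proof.* Work with the dual groups $\operatorname{Tor}$. If a module $N$ lives in weights $\ge s$, filtering it by weight shows that $\operatorname{Tor}^A_j(k,N)$ lives in weights $\ge t_j+s$.

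Taking $N$ to be a syzygy in the minimal resolution of $k$ gives $t_{j+j'}\ge t_j+t_{j'}$. So $D/t_D<\eta'$ implies $t_j\ge(j-D)/\eta'$ for all $j$. This proves one direction of (1), and the other is immediate. Taking $N=A\otimes_{A'}k$ gives (2).

Part (3) follows from the spectral sequence of the filtered bar complex. For (4), note that $\alpha<\eta$ holds exactly when some $\operatorname{Tor}_D$ vanishes in all weights $\le D/\eta$. For each $D$ this is an open condition. ∎

### 3.2. Decomposition by slopes

The next lemma is a form of the slope factorization of shuffle algebras, which goes back to the Lyndon word bases of Kharchenko [Kh] and Rosso.

Suppose $A$ has as a basis the words in an alphabet whose letters have degrees in $\mathbb Z_{>0}\times\mathbb R$, the first coordinate being the weight. Suppose $A$ is a graded braided bialgebra under deconcatenation, with braiding
$$u\otimes w\longmapsto\chi(\deg u,\deg w)\,w\otimes u+\sum w'\otimes u',$$
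where $\chi$ is a $\pm1$-valued bicharacter and each $\deg w'-\deg w$ lies in $\{0\}\times\mathbb R_{>0}$.

The degrees of the prefixes of a word are points in the plane. We call their lower convex hull the *polygon* of the word. Let $A_\nu$ be the span of $1$ and the words whose polygon is a single segment of slope $\nu$. In §2.2, with $\deg v_e=(1,e)$, these are the algebras $S_\nu$.

**Lemma 3.2.1.** *Filter $A$ by the Euclidean length of the polygon. Then $\operatorname{gr}A$ is the tensor product of the algebras $A_\nu$, twisted by a bicharacter. Moreover, $\alpha(A)=\sup_\nu\alpha(A_\nu)$.*

*Proof.* Cutting a word at the corners of its polygon identifies $A$ with $\bigotimes_\nu A_\nu$ as a vector space.

Consider a word occurring in $uw$. By the bialgebra axiom, each of its prefix degrees is the sum of a prefix degree of $u$, a prefix degree of $w$, and a vector $(0,\tau)$ with $\tau\ge0$. So its polygon lies on or above the Minkowski sum of the polygons of $u$ and $w$. Its length is therefore at most the sum of their lengths, with equality only if it is the Minkowski sum.

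A corner of the Minkowski sum has only one such decomposition, and that one has $\tau=0$. Applying the bialgebra axiom at these corners shows that the part of $uw$ of maximal length is obtained by multiplying the pieces of equal slope, with signs given by $\chi$. This proves the first claim.

It follows that $\operatorname{gr}A$, and hence $A$, is free over $A_\nu$. So $\alpha(A_\nu)\le\alpha(A)$.

Conversely, $\operatorname{Ext}_{\operatorname{gr}A}$ is the twisted tensor product of the $\operatorname{Ext}_{A_\nu}$. Let $\eta>\sup_\nu\alpha(A_\nu)$. Each factor is supported in $j\le\eta n+C_\nu$. We may take $C_\nu=0$ unless $A_\nu$ has an element of positive weight at most $1/\eta$, and this happens for only finitely many $\nu$. So $\alpha(A)\le\eta$. ∎

### 3.3. Hopf algebras without square-zero elements

**Theorem 3.3.1.** *Let $S$ be a connected graded Hopf algebra of finite type over $\mathbb C$ which is cofree as a coalgebra. If no nonzero homogeneous element of $S$ has square zero, then $\alpha(S)=0$.*

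For enveloping algebras of graded Lie algebras, results of this kind are due to Bøgvad [Bø] and Aubry–Lemaire [AL]. We cannot reduce to that case by taking an associated graded, since doing so may create zero divisors. Instead we use formality, as in Tamarkin's approach to quantization. The link between Hopf algebras and vanishing lines for $\mathbb E_2$-algebras is also central to [RW].

We work with weight-graded chain complexes, and write bidegrees as (weight, homological degree). We use three standard facts.

* The cobar construction on a connected Hopf algebra $T$ is an $\mathbb E_2$-algebra whose bar construction is $T$ ([Ka], [Lu, §5.2]).
* The derived indecomposables of an augmented $\mathbb E_2$-algebra are the double desuspension of its reduced twofold bar construction [GKRW, Theorem 13.7].
* Over $\mathbb C$, the unital $\mathbb E_2$ operad is equivalent to the Gerstenhaber operad, compatibly with their maps to the commutative operad [Ta, Fr]. We use this to regard dg Gerstenhaber algebras as $\mathbb E_2$-algebras, including over a base ring and in the filtered setting. Those with zero bracket become commutative algebras.

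*Proof of Theorem 3.3.1.*

**Step 1: a model.** Place $S_n^*$ in bidegree $(n,n)$, and let $R$ be the cobar construction on $S^*$. Then $H_{n,n-j}(R)=\operatorname{Ext}_S^{j,n}$. As $S^*$ is a free algebra, the derived $\mathbb E_2$-indecomposables of $R$ lie in bidegrees $(n,n-1)$. So we may replace $R$ by a minimal dg Gerstenhaber algebra
$$R=(\operatorname{Sym}\mathfrak l,\,d),$$
where $\mathfrak l$ is a free Lie algebra for a bracket of degree $1$, concentrated in bidegrees $(n,n-1)$. Since $\operatorname{Sym}^j\mathfrak l$ lies in bidegrees $(n,n-j)$, we have $d\mathfrak l\subset\operatorname{Sym}^2\mathfrak l$. The generators of odd weight are polynomial, and those of even weight are exterior.

For $a$ odd, call a nonzero $z\in\mathfrak l_a^*$ *isotropic* if the algebra map
$$\phi:R\to\mathbb C[\xi],\qquad l\mapsto z(l)\,\xi\quad(l\in\mathfrak l),$$
kills $dR$. Here $\xi$ has bidegree $(a,a-1)$.

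**Step 2: if there is no isotropic element, then $\alpha(S)=0$.** This step follows Halperin's argument for pure Sullivan algebras [Ha]. Write $d=d_0+d_1$, where $d_0$ lowers the number of exterior generators by one and $d_1$ raises it by one. It suffices to bound the homology of $d_0$. This is the Koszul differential on the quadrics $d_0l$, for $l$ of even weight.

Fix $M$, and let $R'$ be the subalgebra generated in weights $\le2M$. Its $d_0$-homology is a finitely generated module over the ring $B$ defined by its polynomial generators and its quadrics. Suppose a point of $\operatorname{Spec}B$ has its first nonzero component in a weight $a\le M$. The quadrics of weight $2a$ then show that this component is isotropic. So there is no such point, and the generators of weight $\le M$ are nilpotent in $B$.

Hence $H(R',d_0)$ is supported in $j\le n/M+C$. Filtering $R$ by the total weight of the remaining generators bounds $H(R,d_0)$ by $H(R',d_0)\otimes\operatorname{Sym}\mathfrak l_{>2M}$, which satisfies the same inequality. Thus $\alpha(S)\le1/M$ for every $M$.

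It remains to show that an isotropic $z\in\mathfrak l_a^*$ gives a square-zero element of $S$.

**Step 3: the coadjoint orbit of $z$.** Put $\Lambda=\mathbb C[\xi^{\pm1}]$, with zero bracket, and extend $\phi$ to $R\otimes\Lambda\to\Lambda$. The graded Lie algebra $\mathfrak n=\mathfrak l[1]$ acts on $R\otimes\Lambda$ by derivations. Let $I$ be the largest $\mathfrak n$-stable subspace of $\ker\phi$.

The subspace $I$ is an ideal for both the product and the bracket. For $l\in\mathfrak l$ and $f\in I$, we have $[l,df]=\pm d[l,f]\pm[dl,f]$. So $I+dI$ is also an $\mathfrak n$-stable subspace of $\ker\phi$, and $dI\subset I$. Thus $L=(R\otimes\Lambda)/I$ is a dg Gerstenhaber algebra over $\Lambda$.

Let $\mathfrak n_z=\{n\in\mathfrak n: z([n,\mathfrak l])=0\}$. This subalgebra contains everything of weight $\ge a$. Let $\mathcal O$ be the graded dual of the coalgebra $U\mathfrak n/\mathfrak n_zU\mathfrak n$. By Poincaré–Birkhoff–Witt, $\mathcal O\cong\operatorname{Sym}((\mathfrak n/\mathfrak n_z)^*)$. The algebra map
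$$R\otimes\Lambda\to\mathcal O\otimes\Lambda,\qquad f\mapsto\bigl(u\mapsto\phi(u\cdot f)\bigr),$$
has kernel $I$. It is surjective, because the functionals $z([-,l])$ span $(\mathfrak n/\mathfrak n_z)^*$.

Let $\mathfrak m=\ker(\phi:L\to\Lambda)$ and $Q=\mathfrak m/\mathfrak m^2$. We conclude that
$$\operatorname{gr}_{\mathfrak m}L=\operatorname{Sym}_\Lambda Q,\qquad\text{and no weight of $Q$ is divisible by $a$.}\tag{3.1}$$

**Step 4: twisted Hochschild homology.** Let $\hbar$ have bidegree $(0,0)$. Write $R_\hbar$ and $L_\hbar$ for $R[\hbar]$ and $L[\hbar]$ with the bracket multiplied by $\hbar$. Filter $L_\hbar$ multiplicatively, with $\mathfrak m$ in filtration $1$ and $\hbar$ in filtration $3$. The differential preserves $\mathfrak m$, and the original bracket lowers the $\mathfrak m$-adic filtration by at most $2$. So $L_\hbar$ is a filtered $\mathbb E_2$-algebra over $\Lambda[\hbar]$, and its associated graded is the commutative algebra $\operatorname{Sym}_\Lambda(Q)[\hbar]$.

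Let $\zeta$ be a primitive $a$th root of unity. Let $\omega$ act by $\zeta^n$ in weight $n$; this automorphism is $\Lambda[\hbar]$-linear. Write $\mathbb E_2=\mathbb E_1\otimes\mathbb E_1$. Using one multiplication, form the $\omega$-twisted cyclic bar construction $\mathcal H$ of $L_\hbar$ over $\Lambda[\hbar]$. The other multiplication makes $\mathcal H$ a filtered $\mathbb E_1$-algebra, with an $\mathbb E_1$-map $L_\hbar\to\mathcal H$.

For a commutative algebra, this construction is the homotopy coequalizer of $1$ and $\omega$ in commutative algebras. Therefore
$$\operatorname{gr}\mathcal H\simeq\operatorname{Sym}_\Lambda\bigl(\operatorname{cone}(1-\omega:Q\to Q)\bigr)[\hbar].$$
By (3.1), the cone is acyclic. So the unit $\Lambda[\hbar]\to\mathcal H$ is an equivalence after completion. Since $R_\hbar$ has nonnegative weights, we obtain an $\mathbb E_1$-map over $\mathbb C[\hbar]$,
$$R_\hbar\longrightarrow\mathbb C[[\hbar]][\xi],\tag{3.2}$$
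which reduces to $\phi$ modulo $\hbar$.

**Step 5: specialization.** In each weight $n$, the bar construction on $R_\hbar$ is a perfect complex over $\mathbb C[\hbar]$. Its homology is $S^*$ at $\hbar=1$ and $\operatorname{Sym}(\mathfrak l[1])$ at $\hbar=0$. Both lie in bidegrees $(n,n)$. So in weights $\le2a$ the homology is locally free over an open set $U\subset\mathbb A^1$ containing $0$ and $1$. Its dual is a family of algebras $S_\hbar$, with fibre $S$ at $\hbar=1$.

Apply the bar construction to (3.2) and dualize. The Koszul dual of $\mathbb C[\xi]$ is exterior on one generator. So we get an element of weight $a$ in $S_\hbar\otimes\mathbb C[[\hbar]]$ with square zero. It is nonzero, since at $\hbar=0$ it restricts to $z$ on $\mathfrak l_a[1]$.

The square-zero lines in weight $a$ form a projective scheme over $U$. We have shown that its generic fibre is nonempty, so its fibre at $\hbar=1$ is nonempty. This contradicts the hypothesis on $S$. ∎

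## 4. Computing the stable range

We first show that $S^\ell_\mu$ has small rate whenever $0<\mu<\ell-1$. We treat bounded slopes in §4.1, treat slopes far from both ends in §§4.2 and 4.3, and combine the two in §4.4.

### 4.1. Bounded slopes

The following proof is a version of Feigin's homomorphism from a shuffle algebra to a skew polynomial ring.

**Proposition 4.1.1.** *For $\mu>0$, the algebra $S^{\mathbb C}_\mu$ is a domain. Hence $\alpha(S^{\mathbb C}_\mu)=0$.*

*Proof.* The second claim follows from the first by Theorem 3.3.1. To prove the first, we change variables twice.

The weight $n$ part of $\mathfrak A(\mathbb C[x])$ is $\mathbb C[x_1,\dots,x_n]$. Put $t_1=x_1$ and $t_r=x_r-x_{r-1}$. Encode $\prod_r t_r^{c_r}/c_r!$ as the word $m^{c_1}f\,m^{c_2}f\cdots m^{c_n}f$ in two letters $m,f$.

In a shuffle contributing to $u*w$, each $t$-variable of $w$ is replaced by the sum of the $t_r$ over the interval it spans. The same holds for $u$, except that $t_r$ gets a factor $-1$ for each letter of $w$ before position $r$. So the product becomes the shuffle product of words in $m,f$, with a factor $-1$ for each pair consisting of an $f$ of $w$ and a later letter of $u$.

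Elements of $S_\mu^{\mathbb C}$ of positive weight are divisible by $x_1$. So it suffices to show that the algebra $A$ spanned by $1$ and all words beginning with $m$ is a domain.

Now encode $mf^{2d_1+\epsilon_1}\cdots mf^{2d_b+\epsilon_b}$, with $\epsilon_i\in\{0,1\}$, as $\prod_i p_i^{d_i}\theta_i^{\epsilon_i}/d_i!$. Here the $p_i$ are polynomial variables and the $\theta_i$ are exterior variables. The signed shuffle product of runs of $f$ is then multiplication. Splitting a run in two is the substitution
$$\theta\mapsto\theta'+\theta'',\qquad p\mapsto p'+p''+\theta'\theta''.$$
Filter $A$ by degree in the $p_i$. In $\operatorname{gr}A$ the term $\theta'\theta''$ disappears, and it suffices to show that $\operatorname{gr}A$ is a domain.

Explicitly, a product $uw$ in $\operatorname{gr}A$ is a sum over the sets $J\subset\{1,\dots,b\}$ of positions of the $m$'s of $u$. Each $m$ of either factor determines an interval, running from its position to just before the next $m$ of that factor, or to $b$ if there is none. Its variable $p$ becomes $\sum p_k$ over this interval. Its variable $\theta$ becomes $\sum\theta_k$ in the case of $u$, and $\sum\varepsilon_k\theta_k$ in the case of $w$, where $\varepsilon_k=(-1)^{\#\{i\in J:\,i>k\}}$.

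Let $\partial=\partial/\partial\theta_b$, which is an odd derivation. Let $D$ be contraction with the alternating form for which $\langle\theta_i,\theta_{i+1}\rangle=1$ and nonadjacent variables pair to zero. Both substitutions preserve this form. To pair a variable of $u$ with one of $w$, use
$$\langle\theta_i+\dots+\theta_b,\ \theta_k\rangle=\delta_{k,b}-\delta_{k,i}-\delta_{k,i-1}.$$
If $i\in J$, then $\varepsilon_{i-1}=-\varepsilon_i$, and an interval of $w$ contains $i$ exactly when it contains $i-1$. So the last variables of $u$ and $w$ pair to $1$, and all other such pairings vanish. Writing $|u|$ for the parity in $\theta$, we get
$$D(uw)=(Du)w+u(Dw)-(-1)^{|u|}\,\partial u\,\partial w.$$
Let $s$ be a variable which anticommutes with odd elements and commutes with even ones. We impose no relation on $s^2$. Since $\partial^2=0$ and $\partial$ commutes with $D$, the last formula shows that
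$$\psi(u)=e^{s^2D}(u+s\,\partial u)$$
is multiplicative.

Suppose $uw=0$, with $u,w$ nonzero, homogeneous, and of minimal total length. The leading coefficients in $s$ of $\psi(u)$ and $\psi(w)$ also have product zero. By minimality, $\partial u=\partial w=0$. The same argument, applied to the exponential of the derivation $\partial/\partial p_b$, shows that $u$ and $w$ do not involve their last $p$-variables. So all their words end in $m$.

Let $E$ delete a final $m$ and kill words ending in $f$. It satisfies $E(uw)=u\,Ew+(-1)^{|w|}Eu\,w$. Take $c,c'\ge1$ maximal with $E^cu\ne0$ and $E^{c'}w\ne0$. Then
$$0=E^{c+c'}(uw)=\pm\binom{c+c'}{c}E^cu\cdot E^{c'}w,$$
contradicting minimality. ∎

### 4.2. A model for large slopes

Fix a rational number $\rho\in[0,2)$ and an integer $H\ge1$. Let $\mu=\lambda+\rho$, with $\lambda$ a nonnegative even integer. We record a Dyck word by its heights $h_r\in\mathbb Z-r\rho$. Its exponents are $e_r=\lambda+\rho+h_r-h_{r-1}$, and their parities do not depend on $\lambda$.

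Call a height *tall* if it exceeds $H$, and put $\Phi=\sum_r\max(h_r-H,0)$. By (2.3), every term of $u*w$ has $\Phi\ge\Phi(u)+\Phi(w)$. Equality holds exactly when
$$h''=\tau=0\quad\text{at every position where $h$ is tall.}\tag{4.1}$$
So $\Phi$ filters $S_\mu$. The associated graded Hopf algebra $G$ has the same basis and coproduct, and its product keeps only the terms satisfying (4.1).

A *peak* of a word is a maximal run of consecutive tall heights. Its *type* is the sequence of these heights. By (4.1), while one factor is at a tall height, the other contributes no letter. So in $G$, the peaks of any term of $u*w$ are those of $u$ together with those of $w$.

**Definition 4.2.1.** For $B\ge H$, the words with all heights at most $B$ span a Hopf subalgebra of $G$. Every transfer is at most $H$. So by (2.2), for $V=\mathbb C[x]$ and $\lambda\geq B$, its structure constants are polynomials in $\lambda$ over $\mathbb Z[1/H!]$. The Hopf axioms hold for infinitely many $\lambda$, hence identically. We obtain a Hopf algebra $G^{H,B}_\rho$ over the polynomial ring $\mathbb Z[1/H!][\lambda]$. It has finite type and is cofree as a coalgebra. We write $G_\rho^{H,B}(\lambda)$ for its specializations.

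**Lemma 4.2.2.** *Let $M\geq1$ and $B=H+2M$. If $B\le\mu\le\ell-1-B$, then*
$$\alpha(S^\ell_\mu)\le\max\bigl(1/M,\ \alpha(G_\rho^{H,B}(\lambda\bmod\ell))\bigr).$$

*Proof.* It suffices to bound the rate of $G=\operatorname{gr}S_\mu^\ell$. Assign to the peak types real numbers which are linearly independent over $\mathbb Q$. Give each block a second degree by summing these numbers over its peaks. Then Lemma 3.2.1 applies to $G$, with the blocks as letters.

If a factor $G_\nu$ has no element of positive weight at most $M$, its rate is at most $1/M$. Otherwise, by linear independence, all its words use the same set $\mathcal E$ of at most $M$ peak types. Let $G_{\mathcal E}\subset G$ be the Hopf subalgebra spanned by the words with all peak types in $\mathcal E$. Lemma 3.2.1, applied to $G_{\mathcal E}$, gives $\alpha(G_\nu)\le\alpha(G_{\mathcal E})$.

A connected Hopf algebra is free over any Hopf subalgebra [MM, Theorem 4.4]. So it now suffices to embed $G_{\mathcal E}$ in $G_\rho^{H,B}(\lambda\bmod\ell)$.

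Number the types in $\mathcal E$. In a peak of the $s$th type, replace each height by the number in $(H+2s-2,\,H+2s]$ congruent to it modulo $2$. This is an injection $w\mapsto w'$ on words, and it preserves the parities of exponents. Call a letter *entering* if it rises into a peak, and *exiting* if it falls out of one. Send
$$w\longmapsto\Bigl(\prod_{\text{entering letters}}\frac{e!}{e'!}\Bigr)\,w',$$
where $e$ and $e'$ are the exponents of the letter in $w$ and $w'$. Both lie in $[0,\ell-1]$, so the factor is a unit. This map respects coproducts.

To check products, note that (4.1) selects the same shuffles and transfers before and after the replacement. No transfer crosses a tall height. So an exponent can drop only at an entering letter or at a letter between two heights $\le H$. It can rise only at an exiting letter or at a letter between two heights $\le H$.

In particular, an exponent which rises ends at most $\mu+H\le\ell-1$, so the relation $x^\ell=0$ removes no term. The only factors of (2.2) changed by the replacement are the factors $e!/(e-k)!$ at entering letters. Our normalization converts these to $e'!/(e'-k)!$. So the map is multiplicative. ∎

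### 4.3. The model at a nonintegral parameter

**Proposition 4.3.1.** *For each $\lambda\in\mathbb C\setminus\mathbb Z$ there is an $H$ such that $G_\rho^{H,B}(\lambda)$ is a domain for all $B\ge H$. Hence its rate is zero.*

*Proof.* We first choose a $p$-adic absolute value on $\mathbb C$ with two properties:

* $|\lambda+i|=|\lambda|$ for all $i\in\mathbb Z$;
* $c_k:=|2\lambda|^k/|k!|$ exceeds $1$ for some $k$.

If $\lambda$ is not an algebraic integer, choose one with $|\lambda|>1$. Then $k=1$ works for odd $p$, and a large power of $2$ works for $p=2$. If $\lambda$ is an algebraic integer, it is irrational. So its minimal polynomial fails to split into linear factors modulo some odd prime $p$. Choose an absolute value for which the residue of $\lambda$ is not in $\mathbb F_p$. Then $k=p$ works.

Let $H$ be the least $k$ with $c_k>1$, and put $r=c_H^{-1/H}<1$. Thus $c_kr^k<1$ for $0<k<H$, and $c_Hr^H=1$. Give a word the norm $r^{\sum h_i}$, and extend to the maximum norm on linear combinations.

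By (2.2) and (2.3), a term of a product of words $u*w$ has norm
$$\|u\|\,\|w\|\cdot r^{\sum h''}\prod_{x,y}c_{k_{xy}}\,r^{\,k_{xy}\operatorname{dist}(x,y)},$$
where $\operatorname{dist}$ is the distance between the positions of two letters in the shuffle. All transfers are at most $H$, so this norm is at most $\|u\|\,\|w\|$. Equality holds exactly when every $h''$ is zero, and every nonzero transfer equals $H$ and joins adjacent letters.

The terms of maximal norm are therefore those of a quasi-shuffle product. One shuffles the blocks of $u$ and $w$ without interrupting any block. One may then merge a block $Y$ of $w$ with an immediately following block $X$ of $u$, by raising the height between them from $0$ to $H$. Write $Y\circ X$ for the merged block.

Order blocks first by weight and then lexicographically by heights. Order words lexicographically by their blocks. Let $u,w$ now be nonzero homogeneous elements. Among the words attaining their norms, let $X_1X_2\cdots$ and $Y_1Y_2\cdots$ be the largest. Consider the word
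$$(Y_1\circ X_1)(Y_2\circ X_2)\cdots,$$
in which a block with no partner is left unchanged.

This word arises from exactly one term of norm $\|u\|\,\|w\|$. Indeed, by maximality, its first block can only be formed by merging first blocks equal to $Y_1$ and $X_1$. The same argument then applies to each later block in turn. All other contributions to this word have smaller norm, so $u*w\ne0$. The last claim follows from Theorem 3.3.1. ∎

### 4.4. All interior slopes

**Proposition 4.4.1.** *Fix $M\ge1$. If $\ell$ is large enough, then $\alpha(S^\ell_\mu)\le1/M$ for all $0<\mu<\ell-1$.*

*Proof.* If $\mu$ has denominator greater than $M$, then $t_1(S_\mu^\ell)>M$, and we are done. So $\rho=\mu\bmod2$ lies in a finite set, and we may fix it.

Let $U_H\subset\operatorname{Spec}\mathbb Z[1/H!][\lambda]$ be the open set where $G_\rho^{H,H+2M}$ has rate less than $1/M$. The union $U$ of the $U_H$ is open in the Noetherian scheme $\operatorname{Spec}\mathbb Z[\lambda]$. So it is the union of finitely many of them.

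By Proposition 4.3.1, $U$ contains every point of characteristic zero other than the integers. The generic fibre of its complement is thus a proper closed subset, so it is a finite set of integers. For large $\ell$, the $\mathbb F_\ell$-points outside $U$ are reductions of these integers. Lemma 4.2.2 therefore gives a constant $C$, independent of $\ell$, such that the claim holds for $C\le\mu\le\ell-1-C$.

There are finitely many remaining $\mu$ in $(0,C)$. For each, Proposition 4.1.1 gives a $D$ with $t_D(S^{\mathbb C}_\mu)>MD$. In weights at most $MD$, the bar complex of $S_\mu^{\mathbb C}$ is a finite complex defined over $\mathbb Z$. For $\ell>\mu MD$, its reduction is the bar complex of $S^\ell_\mu$. So $t_D(S^\ell_\mu)>MD$ for large $\ell$.

Finally, put $e^*=\ell-1-e$. By (2.1) and the congruence $\binom{j^*}{k}\equiv(-1)^k\binom{j+k}{k}$, the map
$$v_{e_1}\cdots v_{e_n}\longmapsto\Bigl(\prod_r(-1)^{re_r}\,e_r!\Bigr)\,v_{e_n^*}\cdots v_{e_1^*}$$
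intertwines $\sigma_r$ with $\sigma_{n-r}$. It carries Dyck words of slope $\mu$ to Dyck words of slope $\ell-1-\mu$. So it identifies the two bar complexes up to signs, which settles the slopes near $\ell-1$. ∎

### 4.5. Proof of Theorem 1.2.1

We may assume $\epsilon<1$. Choose $M$ and $\eta$ with $1/M<\eta<\epsilon$. Take $\ell>M$ large enough for Proposition 4.4.1.

Let $V$ be the ring of $\mathbb Z$-valued functions on $\mathbb F_\ell$. Let $\Omega$ be the dg algebra dual to the bar complex of $\mathfrak A(V)$, with $\operatorname{Ext}^{n-i,n}$ placed in bidegree $(n,i)$. The functionals
$$a(P)=P(0),\qquad b(P)=-\sum_{x\in\mathbb F_\ell}P(x)$$
are cycles of bidegree $(1,0)$. Let $X$ be the cone of right multiplication by $b$ on $\Omega$. Let $Y$ be the cone of left multiplication by $a$ on $X$. We claim that for some $C$,
$$H_{n,i}(Y\otimes\mathbb Q)=0\quad\text{for } i<(1-\eta)n-C.\tag{4.2}$$

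We degenerate $Y$ in three steps, none of which can decrease the dimension of its homology.

1. Reduce modulo $\ell$. Then $V$ becomes $\mathbb F_\ell[x]/(x^\ell-x)$, and $a,b$ become the coefficients of $1$ and $x^{\ell-1}$.
2. Filter by total degree in $x$. This replaces $V$ by $\mathbb F_\ell[x]/(x^\ell)$.
3. Apply the filtration of Lemma 3.2.1.

After these steps, the homology of $\Omega$ is the twisted tensor product of the algebras $\operatorname{Ext}_{S_\mu^\ell}$. The classes $a$ and $b$ lie in the factors $\mu=0$ and $\mu=\ell-1$.

Each of $S_0^\ell$ and $S_{\ell-1}^\ell$ is the signed shuffle algebra on one letter. This is the tensor product of an exterior algebra on a generator of weight $1$ and a divided power algebra $\Gamma$ on a generator of weight $2$. Their Ext algebras are therefore $\mathbb F_\ell[a]\otimes\operatorname{Ext}_\Gamma$ and $\mathbb F_\ell[b]\otimes\operatorname{Ext}_\Gamma$. So the degenerate $Y$ has homology
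$$\operatorname{Ext}_\Gamma\ \otimes\bigotimes_{0<\mu<\ell-1}\operatorname{Ext}_{S^\ell_\mu}\ \otimes\ \operatorname{Ext}_\Gamma.$$

The algebra $\Gamma$ is a tensor product of truncated polynomial algebras of height $\ell$, on generators of weights $2\ell^k$. So $\operatorname{Ext}_\Gamma$ is supported in $j\le n/\ell+1$. By Proposition 4.4.1, each middle factor is supported in $j\le\eta n+C_\mu$. We may take $C_\mu=0$ when $\mu$ has denominator greater than $M$. Since $i=n-j$, this proves (4.2).

From now on use rational coefficients, so that $H_{n,i}(\Omega)=H_i(\operatorname{Hur}_n)$ by Theorem 2.1.2. By Theorem 2.1.1, for fixed $i\ge2$ this group vanishes when $n$ is large. Hence, for fixed $i\ge3$, so does $H_{n,i}(X)$.

Suppose $3\le i<(1-\eta)n-C-1$. By (4.2), multiplication by $a$ gives injections
$$H_{n,i}(X)\hookrightarrow H_{n+1,i}(X)\hookrightarrow H_{n+2,i}(X)\hookrightarrow\cdots.$$
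These groups are eventually zero, so $H_{n,i}(X)=0$.

Now suppose $2\le i<(1-\eta)n-C-2$. By what we just proved, multiplication by $b$ is injective on $H_{n',i}(\Omega)$ for all $n'\ge n$. So $H_i(\operatorname{Hur}_n)=0$.

For large $n$, this range contains all $2\le i\le(1-\epsilon)n$, and $\operatorname{Conf}_n$ has no rational homology in these degrees. Theorem 2.1.1 covers $i=0,1$. ∎

## 5. Deducing the Cohen–Lenstra average

We use three facts from [LL, §§5.3–5.4], for $q$ coprime to $2\ell$.

1. The sum in Theorem 1.1.1 equals $|\mathcal Z_n(\mathbb F_q)|/\ell$. Here $\mathcal Z_n$ is the pointed Hurwitz scheme of connected covers when $n$ is odd, and its part with trivial boundary monodromy when $n$ is even.
2. For $n$ large in terms of $\ell$, each possible boundary monodromy gives exactly one geometrically irreducible component, since $\wedge^2(\mathbb Z/\ell)=0$. So $\mathcal Z_n$ has $\ell\kappa_n$ components.
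3. The étale cohomology of these components over $\overline{\mathbb F}_q$ agrees with the cohomology of the corresponding components of $\operatorname{Hur}_n$, compatibly with the maps to configuration space.

*Proof of Theorem 1.1.1.* Apply the Grothendieck–Lefschetz trace formula to $\mathcal Z_n$, which is smooth of dimension $n$. By Theorem 1.2.1 and Poincaré duality, the groups $H_c^{2n-i}$ of each component agree with those of $\operatorname{Conf}_n$ for $i\le(1-\epsilon)n$, compatibly with Frobenius. These degrees contribute $q^n-q^{n-1}$ per component, which gives the main term.

For $i>(1-\epsilon)n$, Deligne's theorem bounds the eigenvalues of Frobenius on $H_c^{2n-i}$ by $q^{(1+\epsilon)n/2}$. The total Betti number of $\operatorname{Hur}_n$ is at most $2^{n-1}\ell^n$, the dimension of the bar complex in weight $n$. So the error is at most
$$(2\ell)^n\,q^{(1+\epsilon)n/2}.$$
This is at most $q^{(1/2+\epsilon)n}$ when $q\ge(2\ell)^{2/\epsilon}$. ∎
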